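\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tHam}{\widetilde{\operatorname{Ham}}}

\begin{document}

\title{Calabi quasi-morphisms vs. elliptic fibrations on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a K3 surface with an irrational K\"ahler form admits no Calabi quasi-morphism, continuous or not, and does not have the quantitative thick-fiber property. This gives simply connected examples of both phenomena in every even dimension starting from four. The obstruction comes from elliptic fibrations with small fibers, all of which, including the singular ones, can be displaced together with neighborhoods of a definite size.
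\end{abstract}

\tableofcontents

\section{Introduction and main results}

Entov and Polterovich proved that Poisson commuting functions on a closed symplectic manifold always have a non-displaceable joint level set \cite{EP06}. On $\C P^n$ and similar manifolds, this rigidity persists for functions which only almost commute. The reason is the presence of a Calabi quasi-morphism \cite{EP03,EPZ}. We show that on almost every K\"ahler K3 surface the rigidity does not persist, and no such quasi-morphism exists.

\subsection{Quasi-morphisms and thick fibers}

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, and put $\Vol(M)=\int_M\omega^n$. We write $\|\cdot\|$ for the uniform norm. A Hamiltonian $H\colon[0,1]\times M\to\R$, which we do not normalize, generates a flow $\phi_H^t$. It thus defines an element $\widetilde\phi_H$ of the universal cover $\tHam(M)$ of the group of Hamiltonian diffeomorphisms.

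A subset $A\subset M$ is {\it displaceable} if $\phi_H^1(\overline A)\cap\overline A=\emptyset$ for some $H$. The infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over such $H$ is its {\it displacement energy} $e(A)$.

A function $\mu\colon\tHam(M)\to\R$ is a {\it quasi-morphism} if its {\it defect}
$$D(\mu):=\sup_{a,b}|\mu(ab)-\mu(a)-\mu(b)|$$
is finite. It is a {\it Calabi quasi-morphism} if in addition
\begin{equation}\label{eq-cal}
\mu(\widetilde\phi_H)=\Cal(H):=\int_0^1\!\!\int_M H_t\,\omega^n\,dt
\end{equation}
whenever $H$ is supported in $[0,1]\times U$ for some displaceable open set $U$.

Such quasi-morphisms were constructed in \cite{EP03} for monotone manifolds with semi-simple quantum homology, and in \cite{EP08} semi-simplicity was relaxed to the existence of a field summand. Their existence beyond this algebraic setting is a basic problem of the theory; see the survey \cite{En}.

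A related notion was recently introduced by Dickstein \cite{Di}. The {\it $r$-thick fibers} of a map $F\colon M\to\R^k$ are the preimages of closed balls of radius $r$. The manifold has the {\it quantitative thick-fiber property} if there are a positive function $f$ and a continuous function $g\geq0$ with $g(0)=0$ such that every smooth $F$ has a non-displaceable thick fiber, centered at a point of $F(M)$, of radius
$$f(k)\,g\Bigl(\max_{i,j}\|\{F_i,F_j\}\|\Bigr)\;.$$
Dickstein established this property for surfaces, projective spaces and products of spheres. He also showed that it fails on certain irrational four-tori and Kodaira--Thurston manifolds. His obstruction uses circle-valued functions with non-zero constant Poisson brackets, so it requires $b_1(M)>0$.

\subsection{K3 surfaces}

By a {\it K\"ahler K3 surface} we mean a complex K3 surface with a K\"ahler form $\omega$, regarded as a symplectic manifold. It is {\it irrational} if $[\omega]$ is not a real multiple of a rational class. On any given complex K3 surface, almost every K\"ahler class is irrational.

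\begin{thm}\label{thm-qm}
Let $M$ be an irrational K\"ahler K3 surface, or the product of one with any closed connected symplectic manifold. Then $\tHam(M)$ admits no Calabi quasi-morphism.
\end{thm}

No continuity, monotonicity or homogeneity is assumed here. Products with $\C P^{n-2}$ give simply connected examples in every dimension $2n\geq4$. To our knowledge no simply connected example was known, even for Hofer--Lipschitz quasi-morphisms.

Theorem \ref{thm-qm} will be deduced from the following geometric statement, in which $\D\subset\R^2$ denotes the closed unit disc.

\begin{thm}\label{thm-thick}
There is an absolute constant $r>0$ with the following property. For every irrational K\"ahler K3 surface $M$ and every $\epsilon>0$ there is a smooth map $F=(F_1,F_2)\colon M\to\D$ such that $\|\{F_1,F_2\}\|\leq\epsilon$ and all $r$-thick fibers of $F$ are displaceable.
\end{thm}

Thus the quantitative thick-fiber property fails on $M$ already for $k=2$. This is the smallest possible value of $k$, since by \cite{EP06} every single function has a non-displaceable level set.

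\begin{cor}\label{cor-main}
Let $M$ be an irrational K\"ahler K3 surface.
\begin{itemize}
\item[(i)] $M$ contains displaceable open sets of arbitrarily large displacement energy.
\item[(ii)] Let $\zeta\colon C^\infty(M)\to\R$ be any functional which satisfies $\zeta(1)=1$ and vanishes on functions with displaceable support. Then for every $\epsilon>0$ there are smooth functions $u,v\colon M\to[0,1]$ with
\begin{equation}\label{eq-fail}
\|\{u,v\}\|\leq\epsilon\;,\qquad \zeta(u+v)-\zeta(u)-\zeta(v)\geq\delta\;,
\end{equation}
where $\delta>0$ is an absolute constant.
\end{itemize}
\end{cor}

Part (ii) applies to every partial symplectic quasi-state in the sense of \cite{EP06}. It shows that none of them satisfies the {\it one-sided Poisson bracket inequality}
\begin{equation}\label{eq-pb}
\zeta(u+v)-\zeta(u)-\zeta(v)\leq C\sqrt{\|\{u,v\}\|}\;.
\end{equation}
In contrast, \eqref{eq-pb} holds for the quasi-states associated with field summands of quantum homology \cite{EPZ}, and for all partial symplectic quasi-states on closed surfaces \cite{Di}.

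\subsection{What remains for rational classes}

For a polarized K3 surface our construction gives an estimate in terms of the degree.

\begin{thm}\label{thm-pol}
There are constants $c,d_0>0$ such that the following holds. Let $(M,\omega)$ be a K\"ahler K3 surface whose class $[\omega]$ is integral and primitive, with $[\omega]^2=2d$ and $d\geq d_0$. Then $M$ contains a displaceable open set of displacement energy at least $cd$, and every Calabi quasi-morphism on $\tHam(M)$ has defect at least $cd^2$.
\end{thm}

We do not know whether Calabi quasi-morphisms exist in this case. Nor do we decide whether K3 surfaces carry non-linear symplectic quasi-states.

Since the examples in \cite{Di} and in Corollary \ref{cor-main} are all irrational, one might expect rationality of $[\omega]$ to restore \eqref{eq-pb}. For the spectral partial quasi-state, whose definition is recalled in Section \ref{subsec-spec}, this is not so.

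\begin{thm}\label{thm-nil}
There are a six-dimensional symplectic nilmanifold with rational symplectic class and a constant $\delta>0$ with the following property. For its spectral partial quasi-state $\zeta$ and every $\epsilon>0$, there are smooth functions $u,v$ with values in $[0,1]$ satisfying \eqref{eq-fail}.
\end{thm}

\medskip
\noindent{\bf Organization of the paper:}
Section \ref{sec-prelim} lists the known results that we use. In Section \ref{sec-speed} we bound the defect and the displacement energy from below, given a map with small Poisson bracket and displaceable thick fibers. Section \ref{sec-ell}, the core of the paper, constructs such maps on one elliptic K3 surface. In Section \ref{sec-proofs} we transfer them to other K3 surfaces and prove the main results. Section \ref{sec-nil} contains the proof of Theorem \ref{thm-nil}.

\section{Preliminaries}\label{sec-prelim}

\subsection{K\"ahler forms on K3 surfaces}

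A K3 surface $X$ is simply connected, and $H^2(X;\Z)$ is isometric to the even unimodular lattice $\Lambda$ of signature $(3,19)$. Fix an orientation of the maximal positive subspaces of $\Lambda_\R$, and let $O^+(\Lambda)$ be the group of isometries of $\Lambda$ which preserve it.

The real and imaginary parts of a holomorphic two-form, together with a K\"ahler class, orient the maximal positive subspaces of $H^2(X;\R)$. A {\it marking} will mean an isometry $H^2(X;\Z)\to\Lambda$ which respects these orientations. Markings exist, and $O^+(\Lambda)$ acts on them. We need four standard facts; see \cite{Hu,AV,EV}.

\begin{itemize}
\item[(K1)] If the K\"ahler classes of two K\"ahler K3 surfaces coincide under some markings, then the surfaces are symplectomorphic.
\item[(K2)] Let $(X,\Omega)$ be a K\"ahler K3 surface and let $w_j\to[\Omega]$ in $H^2(X;\R)$. For large $j$ the classes $w_j$ are represented by forms $\Omega_j$, K\"ahler for complex structures $J_j$, such that $(\Omega_j,J_j)$ converges smoothly to the given K\"ahler structure.
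\item[(K3)] If $w\in\Lambda_\R$ has $w^2>0$ and is not proportional to a rational vector, then its $O^+(\Lambda)$-orbit is dense in $\{v\in\Lambda_\R : v^2=w^2\}$.
\item[(K4)] $O^+(\Lambda)$ acts transitively on the primitive vectors of any given positive square.
\end{itemize}

Fact (K1) follows from Moser's theorem: by the global Torelli theorem and the surjectivity of the period map, the marked K3 surfaces with a given K\"ahler class form a connected family. Fact (K2) combines the local Torelli theorem with Kodaira--Spencer stability. Fact (K3) is Ratner's theorem \cite{Ra} for the maximal connected subgroup $SO_0(2,19)\subset SO_0(3,19)$, and (K4) is Eichler's criterion.

The next statement, and the idea of using it to transfer symplectic constructions to irrational forms, are due to Entov and Verbitsky \cite{EV}.

\begin{prop}\label{prop-dense}
Let $(M,\omega)$ and $(X,\Omega)$ be K\"ahler K3 surfaces of equal volume, and let $\omega$ be irrational. Then there are symplectic forms $\Omega_j$ on $X$, converging smoothly to $\Omega$, such that each $(X,\Omega_j)$ is symplectomorphic to $(M,\omega)$.
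\end{prop}

\begin{proof}
Mark both surfaces. By (K3) there are $\gamma_j\in O^+(\Lambda)$ with $\gamma_j[\omega]\to[\Omega]$. Represent the classes $\gamma_j[\omega]$ by forms $\Omega_j$ as in (K2). Now compose the marking of $M$ with $\gamma_j$ and apply (K1).
\end{proof}

\subsection{Parallel transport}\label{subsec-transport}

Let $s\colon Y\to[0,1]$ be a smooth bundle with closed fibers $Y_s$. Let $\Theta$ be a closed two-form on $Y$ which is symplectic on each fiber. There is a unique vector field $Z$ with
$$i_Z\Theta=0\;,\qquad ds(Z)=1\;.$$
Its flow preserves $\Theta$, and hence gives a smooth family of symplectomorphisms $Y_0\to Y_s$, called parallel transport; see \cite{MS}.

\subsection{Spectral invariants}\label{subsec-spec}

The material of this subsection is needed only for the statements on displacement energy and for Theorem \ref{thm-nil}.

Put $(G\#H)_t=G_t+H_t\circ(\phi_G^t)^{-1}$. This Hamiltonian generates the path $\phi_G^t\phi_H^t$. Let $c(H)$ be the Floer-theoretic spectral invariant of the fundamental class. With a suitable sign convention it has the following properties \cite{Sc,Oh,Us}.

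\begin{itemize}
\item[(S1)] $c$ is monotone and is continuous in the uniform norm. It satisfies $c(H)=\max H$ if $H$ is constant, or autonomous and $C^2$-small.
\item[(S2)] $c(G\#H)\leq c(G)+c(H)$.
\item[(S3)] $c(H)\leq2e(U)$ if $H$ is supported in $[0,1]\times U$, where $U$ is open and displaceable.
\item[(S4)] If $M$ is aspherical, then $c(H)$ is the action of a contractible one-periodic orbit of $H$. For autonomous $H$, the action of a constant orbit is the value of $H$ there.
\end{itemize}

The {\it spectral partial quasi-state} \cite{EP06} is $\zeta(u)=\lim_{t\to+\infty}c(tu)/t$. By (S1) and (S3), it vanishes on non-negative functions with displaceable support.

\section{When a small bracket forces a large defect}\label{sec-speed}

If the components of a map $F$ almost commute, then the flow of any function of $F$ changes $F$ slowly. We feed this speed limit into the standard fragmentation construction, which goes back to Banyaga \cite{Ba}, and apply it to a large constant Hamiltonian.

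Given $r>0$, choose points $y_1,\dots,y_N\in\R^2$ and smooth functions $f_j\colon\R^2\to[0,1]$ such that $f_j$ is supported within distance $r/2$ of $y_j$ and $\sum_jf_j=1$ on $\D$. Put $g_0=0$ and $g_j=f_1+\dots+f_j$. Let $L$ bound the gradients of all the $f_j$ and $g_j$. The numbers $N$ and $L$ depend only on $r$.

\begin{prop}\label{prop-speed}
Let $M$ be a closed connected symplectic manifold, and let $\epsilon>0$. Let $F\colon M\to\D$ be a smooth map with $\|\{F_1,F_2\}\|\leq\epsilon$, all of whose $r$-thick fibers are displaceable. Put $T=r/(4L\epsilon)$.
\begin{itemize}
\item[(i)] Every Calabi quasi-morphism $\mu$ on $\tHam(M)$ satisfies $D(\mu)\geq T\Vol(M)/N$.
\item[(ii)] If $M$ is a K\"ahler K3 surface, then some displaceable open set $U\subset M$ has $e(U)\geq T/(2N)$.
\item[(iii)] Let $\zeta\colon C^\infty(M)\to\R$ satisfy $\zeta(1)=1$ and vanish on functions with displaceable support. Then there are smooth $u,v\colon M\to[0,1]$ with
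$$\|\{u,v\}\|\leq L^2\epsilon\;,\qquad \zeta(u+v)-\zeta(u)-\zeta(v)\geq1/N\;.$$
\end{itemize}
\end{prop}

\begin{proof}
Define Hamiltonians
$$G_j=T\,g_j\circ F\;,\qquad H^j_t=T\,f_j\circ F\circ\phi^t_{G_{j-1}}\;.$$
Then
\begin{equation}\label{eq-tele}
G_0=0\;,\qquad G_{j-1}\#H^j=G_j\;,\qquad G_N=T\;.
\end{equation}
By the chain rule, along every trajectory $x(t)$ of $G_{j-1}$ we have
$$\Bigl|\frac{d}{dt}F(x(t))\Bigr|=T\,\bigl|\nabla g_{j-1}(F(x(t)))\bigr|\,\bigl|\{F_1,F_2\}(x(t))\bigr|\leq TL\epsilon=\frac r4\;.$$
Hence $H^j_t$ is supported in $\{|F-y_j|\leq3r/4\}$ for all $t\in[0,1]$. This is a compact subset of the displaceable open set $U_j=\{|F-y_j|<r\}$.

(i) A constant Hamiltonian generates the constant path. So \eqref{eq-tele} shows that $\widetilde\phi_{H^1}\cdots\widetilde\phi_{H^N}$ is the identity element, on which $\mu$ vanishes by \eqref{eq-cal}. On the other hand, Hamiltonian flows preserve volume, so
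$$\sum_j\mu(\widetilde\phi_{H^j})=\sum_j\Cal(H^j)=T\sum_j\int_Mf_j\circ F\;\omega^n=T\Vol(M)\;.$$
Therefore $T\Vol(M)\leq(N-1)D(\mu)$.

(ii) By \eqref{eq-tele} and (S1)--(S3),
$$T=c(G_N)\leq\sum_jc(H^j)\leq2\sum_je(U_j)\;.$$

(iii) Put $u_j=f_j\circ F$ and $v_j=g_{j-1}\circ F$. Then $\|\{u_j,v_j\}\|\leq L^2\epsilon$ and $\zeta(u_j)=0$. The sum
$$\sum_j\bigl(\zeta(u_j+v_j)-\zeta(u_j)-\zeta(v_j)\bigr)$$
telescopes to $\zeta(1)-\zeta(0)=1$, so one of its terms is at least $1/N$.
\end{proof}

\section{Displacing the fibers of an elliptic fibration}\label{sec-ell}

We shall enlarge the base of an elliptic fibration, as in Thurston's construction of symplectic forms \cite{Th}. Functions pulled back from the base then almost commute. The difficulty lies in displacing the singular fibers, since the flow of a pulled back function fixes their nodes. We overcome it by choosing a fibration close to one with only cuspidal fibers. Each cusp splits into two nodes, and these are exchanged along a loop which is contractible in the family of smooth surfaces.

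\subsection{A family of Weierstrass surfaces}

Let $\Delta=\{z\in\C : |z|<1\}$. For $z\in\Delta$ consider the Weierstrass equation
\begin{equation}\label{eq-W}
y^2=x^3-3zx+2(t^{12}-1)\;,
\end{equation}
where $t$ is the affine coordinate on $\C P^1$. We regard its coefficients as sections of $\mathcal O(8)$ and $\mathcal O(12)$. The equation then defines a surface $X_z$ in a fixed $\C P^2$-bundle $\rho\colon\mathbb P\to\C P^1$. In the coordinates $t'=1/t$, $x'=x/t^4$, $y'=y/t^6$ it reads
$$y'^2=x'^3-3zt'^8x'+2(1-t'^{12})\;,$$
so the fiber over $t=\infty$ is smooth. The singular fibers lie over the set
\begin{equation}\label{eq-crit}
C_z=\{t\in\C : (t^{12}-1)^2=z^3\}\;.
\end{equation}

Since $|z|<1$, we have $0\notin C_z$. Hence the $t$-derivative $24t^{11}$ of the right-hand side of \eqref{eq-W} is non-zero at every singular point of a fiber. It follows that all the $X_z$, {\it including $X_0$}, are smooth, and that they form a smooth bundle over $\Delta$. Smooth Weierstrass surfaces with coefficients of these degrees are K3 surfaces \cite[Chapter 11]{Hu}. The critical values of $\rho|_{X_z}$ are the points of $C_z$, and for $z\neq0$ there are $24$ of them. We write
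$$X=X_{1/2}\;,\qquad C=C_{1/2}\;.$$

Let $S,E\in H^2(X;\Z)$ be the classes of the section at infinity and of the fiber. Thus $S^2=-2$, $S\cdot E=1$ and $E^2=0$. The divisor at infinity of $\mathbb P$ is relatively ample and cuts out $3S$ on $X$. We may therefore fix a K\"ahler form $\sigma$ on $\mathbb P$ whose restriction to $X$ has class $S+K_0E$, for some positive integer $K_0$.

Identify $\C P^1$ with the unit sphere $S^2\subset\R^3$, and let $\beta$ be the round area form scaled to have total area $1$. For $K>0$ put
$$\Omega_K=\sigma+K\rho^*\beta\;.$$
This form is K\"ahler on every $X_z$. On $X$ we have
\begin{equation}\label{eq-vol}
[\Omega_K]=S+(K+K_0)E\;,\qquad \Vol(X,\Omega_K)=2(K+K_0-1)\;.
\end{equation}

Choose an orthogonal projection $p=(p_1,p_2)\colon S^2\to\D$ which is injective on the finite set $C$, and define
$$F=p\circ\rho\colon X\to\D\;.$$

\begin{lemma}\label{lem-bracket}
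With respect to $\Omega_K$, we have $\|\{F_1,F_2\}\|\leq4\pi/K$.
\end{lemma}

\begin{proof}
Write $dp_1\wedge dp_2=a\beta$, so that $|a|\leq4\pi$. In dimension four,
$$\{F_1,F_2\}\,\Omega_K^2=\pm2\,dF_1\wedge dF_2\wedge\Omega_K=\pm2\,(a\circ\rho)\,\rho^*\beta\wedge\sigma\;.$$
Since $\rho$ is holomorphic, $\rho^*\beta\wedge\sigma\geq0$. It remains to note that
$$\Omega_K^2=\sigma^2+2K\rho^*\beta\wedge\sigma\geq2K\rho^*\beta\wedge\sigma\;.\qedhere$$
\end{proof}

\subsection{Lifting isotopies of the base}

Consider the loop $z(s)=\frac12e^{2\pi is}$, $s\in[0,1]$. Call a Hamiltonian isotopy $\psi_s$ of $(S^2,\beta)$, starting at the identity, {\it admissible} if
$$\psi_s(C)=C_{z(s)}\qquad\text{for all }s\;.$$
The points of $C_{z(s)}$ move smoothly and never collide. Their motion extends to a Hamiltonian isotopy, so admissible isotopies exist.

By \eqref{eq-crit}, the quantity $t^{12}-1$ along each moving point is a continuous square root of $z(s)^3$. It therefore changes sign between $s=0$ and $s=1$. Consequently, for every admissible isotopy,
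\begin{equation}\label{eq-free}
\psi_1\text{ permutes $C$ without fixed points.}
\end{equation}

\begin{prop}\label{prop-lift}
For every admissible isotopy $\psi_s$ there are Hamiltonian diffeomorphisms $\Phi_K$ of $(X,\Omega_K)$ such that
$$\rho\circ\Phi_K\to\psi_1\circ\rho$$
uniformly on $X$ as $K\to\infty$.
\end{prop}

\begin{proof}
{\sc Step 1: construction.} On the five-dimensional manifold
$$Y=\{(m,s)\in\mathbb P\times[0,1] : m\in X_{z(s)}\}$$
consider the map $q(m,s)=\psi_s^{-1}(\rho(m))\in S^2$ and the closed two-form
$$\Theta_K=\sigma+Kq^*\beta\;.$$
Each $\psi_s$ preserves $\beta$, so $\Theta_K$ restricts to $\Omega_K$ on every slice $X_{z(s)}$. Let $Z_K$ be the vector field associated with $\Theta_K$ in Section \ref{subsec-transport}, and let
$$\Phi_{K,s}\colon(X,\Omega_K)\to(X_{z(s)},\Omega_K)$$
be the resulting parallel transport. Put $\Phi_K=\Phi_{K,1}$.

\medskip\noindent
{\sc Step 2: $\Phi_K$ is Hamiltonian.} The form $\Omega_K$ pulls back to a closed, fiberwise symplectic form on the total space of the bundle $\{X_z\}_{z\in\Delta}$. Parallel transport for this form along the straight segment from $1/2$ to $z$ gives symplectomorphisms $P_z\colon X\to X_z$. They depend smoothly on $z\in\Delta$, and $P_{1/2}$ is the identity. This is where the smoothness of $X_0$ is used.

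Now $P_{z(s)}^{-1}\circ\Phi_{K,s}$ is a symplectic isotopy of $X$ from the identity to $\Phi_K$. It is Hamiltonian because $H^1(X;\R)=0$.

\medskip\noindent
{\sc Step 3: the speed away from $C$.} Take $\eta>0$ so small that the open discs of spherical radius $\eta$ centered at the points of $C$ have disjoint closures. Let $B_\eta$ be their union. We claim that
\begin{equation}\label{eq-slow}
|dq(Z_K)|\leq A_\eta/K\qquad\text{on }Y_\eta:=q^{-1}(S^2\setminus B_\eta)\;,
\end{equation}
with $A_\eta$ independent of $K$.

By admissibility, the map $(q,s)\colon Y\to S^2\times[0,1]$ is a submersion at every point of the compact set $Y_\eta$. Its fibers there are smooth complex curves, so $\sigma$ is non-degenerate on their tangent planes $V$. Let $W\subset TY$ be the $\sigma$-orthogonal complement of $V$. It does not depend on $K$, and $(dq,ds)$ identifies it with $TS^2\oplus\R$.

For $\xi\in V$ we have $\sigma(Z_K,\xi)=\Theta_K(Z_K,\xi)=0$. Hence $Z_K\in W$, and under the above identification $Z_K=(w,1)$ with $w=dq(Z_K)$. Write
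$$\sigma|_W=h\beta+ds\wedge\alpha\;,$$
where $\alpha$ is a covector on $S^2$. Both $h$ and $\alpha$ depend continuously on the point of $Y_\eta$, and neither depends on $K$. Moreover $h>0$. Indeed, $W\cap\ker ds$ is a complex line on which $d\rho$ is a complex linear isomorphism, and $\psi_s$ preserves orientation.

Restricting the equation $i_{Z_K}\Theta_K=0$ to $W\cap\ker ds$ gives
$$(h+K)\,i_w\beta+\alpha=0\;.$$
As $\alpha$ is bounded on $Y_\eta$, this proves \eqref{eq-slow}.

\medskip\noindent
{\sc Step 4: conclusion.} For $m\in X$ consider the path $\gamma(s)=q(\Phi_{K,s}(m),s)$. It joins $\rho(m)$ to $\psi_1^{-1}(\rho(\Phi_K(m)))$. By \eqref{eq-slow}, the part of $\gamma$ outside $B_\eta$ has length at most $A_\eta/K$. For large $K$ this is less than the distance between any two discs of $B_\eta$, so $\gamma$ meets at most one of them. Splitting $\gamma$ at its first and last visits to the closure of that disc, if there is one, we obtain
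$$\operatorname{dist}(\gamma(0),\gamma(1))\leq2\eta+A_\eta/K\;.$$
This bound is uniform in $m$, and $\eta$ can be taken arbitrarily small. Thus $\psi_1^{-1}\circ\rho\circ\Phi_K\to\rho$ uniformly, as required.
\end{proof}

\subsection{Thick fibers}

\begin{prop}\label{prop-disp}
There are closed discs $D_1,\dots,D_l\subset\R^2$ and constants $r,K_1>0$ such that:
\begin{itemize}
\item[(i)] every closed disc of radius $r$ which meets $\D$ lies in some $D_i$;
\item[(ii)] for all $K\geq K_1$, each set $F^{-1}(D_i)$ is displaceable in $(X,\Omega_K)$.
\end{itemize}
\end{prop}

\begin{proof}
Fix an admissible isotopy $\tau_s$. Let $y\in\D$ and put $Q=p^{-1}(y)$. This set has at most two points, and at most one of them lies in $C$.

Choose a Hamiltonian isotopy $\theta_s$, compactly supported in $S^2\setminus C$, such that $\theta_1$ moves $Q\setminus C$ off the finite set $\tau_1^{-1}(Q)$. Then $\psi_s=\tau_s\theta_s$ is admissible, and $\psi_1(Q\setminus C)$ is disjoint from $Q$. If $Q$ contains a point of $C$, then by \eqref{eq-free} its image under $\psi_1$ is a different point of $C$, which does not belong to $Q$. Thus $\psi_1(Q)\cap Q=\emptyset$.

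Since $S^2$ is compact, there is a closed disc $D$ centered at $y$ such that $p^{-1}(D)$ and $\psi_1(p^{-1}(D))$ are at positive distance from each other. By Proposition \ref{prop-lift}, the diffeomorphism $\Phi_K$ displaces $F^{-1}(D)=\rho^{-1}(p^{-1}(D))\cap X$ for all large $K$.

The interiors of finitely many such discs cover $\D$. This gives (ii), and (i) follows from the Lebesgue number lemma.
\end{proof}

From now on $r$ denotes the constant of Proposition \ref{prop-disp}. The corresponding numbers $N$ and $L$ of Section \ref{sec-speed} are then absolute constants too.

\section{Proofs of the results on K3 surfaces}\label{sec-proofs}

\noindent{\bf Proof of Theorem \ref{thm-thick}:}
Rescale $\Omega_K$ to have the same volume as $M$. By \eqref{eq-vol}, the rescaled form is
$$\Omega'_K=\Bigl(\frac{\Vol(M)}{2(K+K_0-1)}\Bigr)^{1/2}\Omega_K\;.$$
Rescaling does not change the group of Hamiltonian diffeomorphisms. By Lemma \ref{lem-bracket}, with respect to $\Omega'_K$ we have
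$$\|\{F_1,F_2\}\|\leq\frac{4\pi}{K}\Bigl(\frac{2(K+K_0-1)}{\Vol(M)}\Bigr)^{1/2}\;,$$
which tends to zero as $K\to\infty$. Fix $K\geq K_1$ for which the right-hand side is less than $\epsilon$. By Proposition \ref{prop-disp}, there are Hamiltonians $R^1,\dots,R^l$ whose time-one maps with respect to $\Omega'_K$ displace the compact sets $F^{-1}(D_1),\dots,F^{-1}(D_l)$, respectively.

Let $\Omega$ be a symplectic form on $X$ which is sufficiently $C^1$-close to $\Omega'_K$. The inequality $\|\{F_1,F_2\}\|<\epsilon$ still holds for $\Omega$. The time-one maps of the same functions $R^i$ with respect to $\Omega$ are uniformly close to the original ones, so they still displace the sets $F^{-1}(D_i)$. By Proposition \ref{prop-disp}(i), all $r$-thick fibers of $F$ are therefore displaceable in $(X,\Omega)$.

By Proposition \ref{prop-dense}, such a form $\Omega$ can be chosen with $(X,\Omega)$ symplectomorphic to $M$. Transporting $F$ to $M$ completes the proof.
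\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm-qm}:}
For every $\epsilon>0$, Theorem \ref{thm-thick} provides a map on the K3 surface which satisfies the hypotheses of Proposition \ref{prop-speed}. In the case of a product, pull back both the map and the displacing Hamiltonians. The hypotheses then continue to hold. A Calabi quasi-morphism would thus satisfy
$$D(\mu)\geq\frac{r\Vol(M)}{4LN\epsilon}$$
for every $\epsilon>0$, which is impossible.
\qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor-main}:}
Apply parts (ii) and (iii) of Proposition \ref{prop-speed} to the maps of Theorem \ref{thm-thick}, and take $\delta=1/N$.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm-pol}:}
Put $K=d+1-K_0$. If $d_0$ is large enough, then $K\geq\max(K_1,d/2)$. By \eqref{eq-vol}, the class $[\Omega_K]=S+(d+1)E$ has square $2d$. It is primitive, since its product with $E$ equals $1$. By (K4) and (K1), the manifold $(M,\omega)$ is symplectomorphic to $(X,\Omega_K)$.

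In view of Lemma \ref{lem-bracket} and Proposition \ref{prop-disp}, we may apply Proposition \ref{prop-speed} with $\epsilon=8\pi/d$. Then $T=rd/(32\pi L)$ and $\Vol(M)=2d$, and both assertions follow.
\qed

\begin{rem}
The maps $F$ of Theorem \ref{thm-thick} almost commute, but they are far from every commuting pair. Indeed, suppose that $G\colon M\to\R^2$ is smooth and $|G-F|\leq r$ everywhere. Each fiber of $G$ then lies in an $r$-thick fiber of $F$, and so is displaceable. By the non-displaceable fiber theorem \cite{EP06}, the components of $G$ cannot Poisson commute.
\end{rem}

\section{A rational example}\label{sec-nil}

Here we prove Theorem \ref{thm-nil}. The small Poisson bracket now comes from the level of a circle-valued moment map, and not from the cohomology class. As in \cite{Di}, we use brackets of circle-valued functions to produce displacement.

On $\R^6$ with coordinates $(s,w,x_1,y_1,x_2,y_2)$ consider the transformations which send this point to
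$$(s+a,\;\; w-bx_2+k,\;\; x_1+b,\;\; y_1-ax_2+l,\;\; x_2+m,\;\; y_2+n)\;.$$
For real parameters they form a nilpotent Lie group acting simply transitively. For integer parameters they form a cocompact lattice in it. Let $M$ be the quotient of $\R^6$ by this lattice. The form
$$\omega=ds\wedge(dw+x_1dx_2)+dx_1\wedge(dy_1+s\,dx_2)+dx_2\wedge dy_2$$
is invariant, closed and non-degenerate. It has integer coefficients in an invariant coframe which is rational with respect to the lattice. Hence $[\omega]$ is rational, by the rational form of Nomizu's theorem \cite{No}.

Up to the sign convention, the Poisson bivector is
$$\partial_s\wedge\partial_w+\partial_{x_1}\wedge\partial_{y_1}+(\partial_{x_2}-x_1\partial_w-s\,\partial_{y_1})\wedge\partial_{y_2}\;.$$
On the open subset $\{0<s<1\}$ of $M$, the map $y=(y_1,y_2)$ to $\mathbb T^2=\R^2/\Z^2$ is well defined. For functions $f,g$ of $(s,y)$ we get
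\begin{equation}\label{eq-nil}
\{f,g\}=\pm s\,(\partial_{y_1}f\,\partial_{y_2}g-\partial_{y_2}f\,\partial_{y_1}g)\;.
\end{equation}

Let $0<\eta<1/4$. Choose a smooth function $\chi=\chi(s)$ with values in $[0,1]$, supported in $[\eta,2\eta]$, whose critical values are exactly $0$ and $1$. Its Hamiltonian vector field is $\pm\chi'(s)\partial_w$. Non-constant trajectories lift to straight lines in $\R^6$, so all contractible periodic orbits are constant. By (S4), $c(t\chi)\in\{0,t\}$ for all $t>0$. By (S1), this quantity is continuous in $t$ and equals $t$ for small $t$. Therefore
\begin{equation}\label{eq-heavy}
\zeta(\chi)=1\;.
\end{equation}

Fix, independently of $\eta$, a smooth partition of unity $h_1,\dots,h_J$ on $\mathbb T^2$ with displaceable supports. Put
$$u_j=\chi(s)h_j(y)\;,\qquad v_j=u_1+\dots+u_{j-1}\;.$$
Suppose that the flow of a Hamiltonian $H_t$ on $\mathbb T^2$ displaces $\supp h_j$. Let $\kappa(s)$ be a cut-off function which is supported in $(0,1)$ and equals $1$ on $[\eta,2\eta]$. By \eqref{eq-nil}, the flow of $\pm\kappa(s)s^{-1}H_t(y)$ preserves $s$. For the appropriate sign, it covers the flow of $H_t$ when $s\in[\eta,2\eta]$. Thus it displaces $\supp u_j$, and so $\zeta(u_j)=0$.

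It now follows from \eqref{eq-heavy} that
$$\sum_j\bigl(\zeta(u_j+v_j)-\zeta(u_j)-\zeta(v_j)\bigr)=\zeta(\chi)=1\;,$$
so one of the summands is at least $\delta:=1/J$. Formula \eqref{eq-nil} involves no derivatives in $s$. Hence $\|\{u_j,v_j\}\|\leq A\eta$, where $A$ depends only on the partition of unity. Taking $\eta$ small completes the proof.
\qed

\begin{thebibliography}{99}

\bibitem{AV} E. Amerik and M. Verbitsky, {\it Teichm\"uller space for hyperk\"ahler and symplectic structures}, J. Geom. Phys. {\bf 97} (2015), 44--50.

\bibitem{Ba} A. Banyaga, {\it Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. {\bf 53} (1978), 174--227.

\bibitem{Di} A. Dickstein, {\it Quantitative thick-fiber property}, preprint (2026), arXiv:2611.31071.

\bibitem{En} M. Entov, {\it Quasi-morphisms and quasi-states in symplectic topology}, Proceedings of the ICM (Seoul, 2014), Vol. II, 1147--1171.

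\bibitem{EP03} M. Entov and L. Polterovich, {\it Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003), no. 30, 1635--1676.

\bibitem{EP06} M. Entov and L. Polterovich, {\it Quasi-states and symplectic intersections}, Comment. Math. Helv. {\bf 81} (2006), 75--99.

\bibitem{EP08} M. Entov and L. Polterovich, {\it Symplectic quasi-states and semi-simplicity of quantum homology}, in: Toric topology, Contemp. Math. {\bf 460}, Amer. Math. Soc., 2008, 47--70.

\bibitem{EPZ} M. Entov, L. Polterovich and F. Zapolsky, {\it Quasi-morphisms and the Poisson bracket}, Pure Appl. Math. Q. {\bf 3} (2007), 1037--1055.

\bibitem{EV} M. Entov and M. Verbitsky, {\it Unobstructed symplectic packing for tori and hyper-K\"ahler manifolds}, J. Topol. Anal. {\bf 8} (2016), 589--626.

\bibitem{Hu} D. Huybrechts, {\it Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{MS} D. McDuff and D. Salamon, {\it Introduction to symplectic topology}, third edition, Oxford University Press, 2017.

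\bibitem{No} K. Nomizu, {\it On the cohomology of compact homogeneous spaces of nilpotent Lie groups}, Ann. of Math. {\bf 59} (1954), 531--538.

\bibitem{Oh} Y.-G. Oh, {\it Construction of spectral invariants of Hamiltonian paths on closed symplectic manifolds}, in: The breadth of symplectic and Poisson geometry, Progr. Math. {\bf 232}, Birkh\"auser, 2005, 525--570.

\bibitem{Ra} M. Ratner, {\it Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. {\bf 63} (1991), 235--280.

\bibitem{Sc} M. Schwarz, {\it On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. {\bf 193} (2000), 419--461.

\bibitem{Th} W. Thurston, {\it Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. {\bf 55} (1976), 467--468.

\bibitem{Us} M. Usher, {\it The sharp energy-capacity inequality}, Commun. Contemp. Math. {\bf 12} (2010), 457--473.

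\end{thebibliography}

\end{document}
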